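\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\E}{\mathcal E}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2.}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On the self-similar implosion of a three dimensional viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth solutions of the three dimensional barotropic Navier-Stokes equations are known to implode for most adiabatic exponents $\gamma<1+2/\sqrt3$, where viscosity is a perturbation of an Euler singularity. We prove implosion for every $\gamma\ge6$, and for every $\gamma>1+2/\sqrt3$ outside a set which can accumulate only at $3$. Blow up from smooth data with positive density thus occurs for all but countably many $\gamma>1$. The new singularities are of type I: they converge to exact backward self-similar solutions of the viscous equations, which we construct by a shooting argument.
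\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
We study the barotropic Navier-Stokes system in $\RR^3$,
\begin{equation}\label{NS}
\left|\begin{array}{l}
\pa_t\rho+\dv(\rho u)=0\\
\rho(\pa_tu+u\cdot\nabla u)+\nabla\pi=\mu\Delta u+\mu'\nabla\dv u\\
\pi=\frac{\gamma-1}{\gamma}\rho^\gamma
\end{array}\right.
\end{equation}
with constant viscosities $\mu>0$, $\mu+\mu'>0$. The question is for which $\gamma>1$ a smooth solution without vacuum can break down.

\subsection{Breakdown of viscous compressible flows}
Xin \cite{Xin} ruled out global smooth solutions with compactly supported density. The first singularities with positive density are due to Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2}. They constructed smooth finite energy solutions of \eqref{NS} which implode, for
$$1<\gamma<\gamma_*:=1+\frac2{\sqrt3}$$
outside a countable set. The values $\gamma=\frac75$ and $\gamma=\frac53$ were treated by Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG} and by Shao, Wang, Wei and Zhang \cite{SWWZ}. Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS} removed the spherical symmetry. The method has since been extended to degenerate viscosities \cite{CLZ} and to heat conducting fluids \cite{GH}.

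In all these works the profile solves the Euler equations and concentrates at a scale $(T-t)^{1/r}$. A constant viscosity is negligible when $r>\frac{2\gamma}{\gamma+1}$, and the smooth Euler profiles used there are that fast only when $\gamma<\gamma_*$. To our knowledge, no blow up with positive density was known for any $\gamma\ge\gamma_*$.

The borderline speed $r=\frac{2\gamma}{\gamma+1}$ corresponds to the exact scaling of \eqref{NS}. Lei and Xin \cite{LX} used this scaling to exclude singularities for which $(T-t)\|\dv u\|_{L^\infty}$ is small. For heat conducting fluids, small backward self-similar solutions were excluded in \cite{GIL}.

\subsection{Statement of the result}
Let
\begin{equation}\label{par}
g=\frac1\gamma,\qquad \beta=\frac{1+g}2,\qquad r=\frac1\beta=\frac{2\gamma}{\gamma+1}\in(1,2).
\end{equation}

\begin{theorem}[Self-similar viscous implosion]\label{main}
There is a set $\E\subset(\gamma_*,6)$, which contains $3$ and has no accumulation point except possibly $3$, such that the following holds for all $\gamma>\gamma_*$, $\gamma\notin\E$.

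\noindent{\em 1. Profile.} There are smooth positive radial functions $R,a$ on $\RR^3$, with $R\asymp\la Z\ra^{r-2}$ and $a\lesssim\la Z\ra^{-r}$, such that
\begin{equation}\label{ss}
\rho_S=\frac{R(Z)}{(T-t)^{g}},\qquad u_S=-\frac{a(Z)\,x}{T-t},\qquad Z=\frac x{(T-t)^\beta}
\end{equation}
solves \eqref{NS} for $t<T$.

\noindent{\em 2. Blow up from localized data.} Given $\rho_\infty>0$ and $T>0$ small, there are spherically symmetric data with $\rho_0>0$ and $(\rho_0-\rho_\infty,u_0)\in C_c^\infty(\RR^3)$ whose solution is smooth on $[0,T)$ and satisfies, uniformly in $Z\in\RR^3$ as $t\uparrow T$,
$$(T-t)^{g}\rho\big(t,(T-t)^\beta Z\big)\to R(Z),\qquad (T-t)^{1-\beta}u\big(t,(T-t)^\beta Z\big)\to-a(Z)Z.$$
In particular, for some $c_\rho,c_u>0$,
$$\|\rho(t)\|_{L^\infty}=\frac{c_\rho+o(1)}{(T-t)^{\frac1\gamma}},\qquad\|u(t)\|_{L^\infty}=\frac{c_u+o(1)}{(T-t)^{\frac{\gamma-1}{2\gamma}}}.$$

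\noindent{\em 3. Stability.} This blow up persists under small smooth perturbations of the data, without symmetry, after a correction in a finite dimensional space. See Proposition \ref{stab} for the precise statement.
\end{theorem}

Together with \cite[Theorem 1.1]{MRRS2}, in which the density tends to zero at infinity, this gives:

\begin{corollary}
For all but countably many $\gamma>1$, there is a smooth solution of \eqref{NS} with positive density whose density becomes unbounded in finite time.
\end{corollary}

\subsection{Comments on the result}\ 

\smallskip\noindent{\em 1. Type I blow up.} Inertia, pressure and viscosity have the same size in \eqref{ss}, whereas the singularities of \cite{MRRS2} are of type II. At the origin $(T-t)\dv u\to-1/\gamma$, so some smallness is necessary in \cite{LX}.

\smallskip\noindent{\em 2. The range.} There is no exceptional value in $[6,\infty)$. In particular the exponent $\gamma=7$, commonly used for water, is covered. No step of the proof is computer assisted.

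\smallskip\noindent{\em 3. What is not proved.} We do not obtain blow up for every $\gamma>1$. The values left open are $\gamma_*$, the set $\E$, and the exceptional values of \cite{MRRS2} not covered by later work. The value $\gamma=3$ is a true exception to the first part of Theorem \ref{main}, see Remark \ref{three}. The other points of $\E$ are those for which one specific inviscid orbit is $C^\infty$ at a sonic point. We do not know whether a profile exists for them.

\subsection{Strategy of the proof}
\subsubsection{The profile equation}
The profile solves an ODE in four variables, and the solutions which are regular at $Z=0$ form a one parameter family indexed by the central pressure. The local Reynolds number tends to infinity with $Z$, so the ODE becomes a slow-fast system whose fold is the sonic line. A decaying profile must end on the repelling supersonic sheet. It is a canard, in the terminology of \cite{SW}; canards were used for steady viscous transonic flows in \cite{CKW}.

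\subsubsection{Shooting}
For large central pressure the solution is trapped in the subsonic region. For small central pressure it converges to the inviscid flow around a collapsing cavity, studied by Hunter \cite{Hun} and Lazarus \cite{Laz}, and then escapes through a rarefaction. A solution which does neither need not decay, since it may run through infinitely many viscous shocks. We count these cycles to show that some parameter does give a decaying profile.

\subsubsection{The exceptional set}
For $\gamma<6$ the cavity orbit may end at a sonic node. We show that escape can then fail only if this orbit is $C^\infty$ up to the node. This is a nonlinear analogue of Matkowsky's condition for resonance at a turning point \cite{Mat}. Smoothness is an analytic condition on $\gamma$, and we check that it does not hold identically.

\subsubsection{Localization}
We follow the scheme of \cite{MRRS2}, also used in \cite{BCG,CGSS}: damp the tail of the profile, prove linear decay modulo finitely many modes, close a high order energy estimate, and apply Brouwer's theorem. Here viscosity is part of the linearized operator, and no repulsivity condition on the sound speed is needed.

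\subsection{Organization}
Section \ref{ode} derives the ODE and section \ref{large} studies it at large Reynolds number. Section \ref{shoot} contains the shooting argument. Sections \ref{cav} and \ref{esc} produce an escaping solution. Section \ref{pde} constructs the localized solutions and proves Theorem \ref{main}.

\subsection*{Notations}
After multiplying $\rho$ and $x$ by constants, we assume $\pi=\rho^\gamma$ and $\mu+\mu'=1$. We write $s=T-t$, and identify $Z$ with $|Z|$ for radial functions. Constants $c,C>0$ may depend on $\gamma$. We set
$$F(a)=2(a-g)\Big(a-\frac\beta2\Big),\qquad a_1=\frac2{3\gamma-1},\qquad a_2=\min\Big\{g,\frac\beta2\Big\},\qquad a_3=\max\Big\{g,\frac\beta2\Big\}.$$
If $\gamma>\gamma_*$ and $\gamma\ne3$, then
\begin{equation}\label{order}
\frac g3<a_1<a_2<a_3<\frac12<\beta.
\end{equation}
We assume this in sections \ref{ode}, \ref{large}, \ref{shoot} and \ref{esc}, except in Remark \ref{three}.

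\section{Self-similar renormalization}\label{ode}

\subsection{The profile equation}
For a flow of the form \eqref{ss}, let
$$v=\beta-a,\qquad\delta=3a+Z\pa_Za=-s\dv u_S,\qquad P=R^\gamma,\qquad M=RZ^2v.$$
The quantity $M$ is the local Reynolds number. The material derivative of a function of $Z$ is $s^{-1}vZ\pa_Z$, and we write ${}'=\frac d{d\xi}=vZ\pa_Z$. Since $u_S$ is a gradient, the viscous force is $\nabla\dv u_S$, and \eqref{NS} becomes
\begin{equation}\label{sys}
\left|\begin{array}{ll}
a'=v(\delta-3a),& P'=P(\gamma\delta-1),\\
M'=(1+a)M,\quad&(\delta+P)'=M\big(a(1-a)+a'\big).
\end{array}\right.
\end{equation}
Conversely, for a solution of \eqref{sys} with $M,P,v>0$, the function $Z=(M/vP^g)^{1/2}$ satisfies $Z'=vZ$, and we recover a solution of \eqref{NS}. Set
$$q=\delta-g,\qquad p=\frac PM,\qquad z=\frac{\gamma p}v,\qquad\sigma=v-\gamma p=v(1-z).$$
The flow is subsonic for $z>1$ and supersonic for $z<1$. Since $a(1-a)-v(3a-g)=F(a)$,
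\begin{equation}\label{q}
q'=M\big(F(a)+\sigma q\big),\qquad p'=p(\gamma q-1-a),\qquad\frac{z'}z=(\gamma+1)\delta-2-4a.
\end{equation}

For $\theta\ge0$, the point $(a,\delta,P,M)=(\frac g3,g,\theta,0)$ is an equilibrium of \eqref{sys} with eigenvalues $1+\frac g3$, $0$, $-\gamma\theta$ and $-3\beta+g$. Its unstable curve is analytic in $M$ and continuous in $\theta$. We call {\em the orbit $\theta$} its branch $M>0$, normalized by $M\sim e^{(1+g/3)\xi}$ as $\xi\to-\infty$. On it $q>0$ near $\xi=-\infty$, because $F(\frac g3)>0$. For $\theta>0$, $Z^2$ is an analytic function of $M$ with nonzero derivative at $0$. Hence $R$ and $a$ are smooth at the origin of $\RR^3$.

\subsection{Escaping and decaying orbits}
An orbit is {\em admissible} up to time $\xi$ if $\delta>ga$ on $(-\infty,\xi]$. It {\em escapes} at the first time when $\delta=ga$. From \eqref{sys},
\begin{equation}\label{G}
(\delta+P-Ma)'=-2Ma^2.
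\end{equation}
An admissible orbit therefore satisfies $0<a<\beta$, $a'>-3av>-1$ and $\delta+P\le g+\theta+M$. So an orbit which does not escape is global, and $M\to\infty$ along it.

\begin{lemma}[Escape is transversal]\label{trans}
Let $\theta>0$. At the escape time, $(\delta-ga)'<0$. Hence the set of escaping $\theta>0$ is open and the escape time is continuous on it.
\end{lemma}

\begin{proof}
Let $U=(3-g)v$ and $\kappa=U-(1-a)$. Where $\delta=ga$, we have $a'=-aU$, $p'=-2p$ and $\delta'=M(p(1-a)-a\kappa)$. Suppose that also $\delta'=ga'$. Then $p>0$ gives $M\kappa>gU$, hence $U>1-a$ and $M>g$. Differentiating once more,
$$\frac{(\delta-ga)''}a=M\Big[\kappa\Big(\frac U{1-a}-2\Big)-(2-g)aU\Big]+gU\Big[-\kappa+(3-g)a-\frac{aU}{1-a}\Big].$$
Since $1<\frac U{1-a}\le(3-g)\beta<2$, the right hand side is less than $(g-M)(2-g)aU<0$. This is impossible at a first zero of $\delta-ga$.
\end{proof}

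An orbit $\theta>0$ is {\em decaying} if it does not escape and $a\le a_1$, $\delta<g$ for all large $\xi$.

\begin{lemma}[Decaying orbits are profiles]\label{prof}
A decaying orbit defines smooth positive functions $R,a$ on $\RR^3$ with
\begin{equation}\label{symb}
\inf v>0,\qquad R\asymp\la Z\ra^{r-2},\qquad|\nabla^{j+1}\log R|\lesssim_j\la Z\ra^{-j-1},\qquad|\nabla^ja|\lesssim_j\la Z\ra^{-r-j}\quad(j\ge0).
\end{equation}
\end{lemma}

\begin{proof}
For large $\xi$ we have $p'\le-p$, so $\Theta=p+\delta/M=O(e^{-\xi})$. By \eqref{G}, $X=a-\Theta$ satisfies
$$X'=2a^2-(1+a)X=-a(1-a)+(1+a)\Theta.$$
Hence $a$ decays exponentially, and $a$ and $\delta=3a+a'/v$ are integrable at $+\infty$. It follows that $M\asymp e^\xi$, $P\asymp e^{-\xi}$ and $Z\asymp e^{\beta\xi}$. From $(e^\xi X)'=ae^\xi(X+2\Theta)$ and Gronwall's lemma, $a=O(e^{-\xi})$. Now write
$$\delta'=M\sigma\delta+M\big(a(1-a)-3av\big)+P,\qquad M\sigma\asymp e^\xi.$$
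Suppose that $\delta^{(i)}=O(e^{-\xi})$ for $i<j$. Then $w=\delta^{(j)}$ grows at most exponentially and solves $w'=(M\sigma+O(1))w+O(1)$. Integrating from $+\infty$ gives $w=O(e^{-\xi})$. By induction this holds for all $j\ge0$. Since $Z\pa_Z=v^{-1}\pa_\xi$ and $gr=2-r$, we obtain \eqref{symb}.
\end{proof}

\begin{remark}[The value $\gamma=3$]\label{three}
For $\gamma=3$ there is no smooth radial profile with $R>0$ and $R\to0$ at infinity. Indeed, the continuity equation forces $\delta=g$ and $a=\frac g3$ at the origin. The function $v$ stays positive, because $M=RZ^2v$ increases when $a$ is near $\beta$. Here $F=2(a-\frac13)^2\ge0$, while $q\to0$ and $M\sigma\to-\gamma R(0)^\gamma$ as $\xi\to-\infty$. So \eqref{q} gives $q\ge0$, and $P'=\gamma Pq$ shows that $R$ is nondecreasing.
\end{remark}

\section{The flow at large Reynolds number}\label{large}

\subsection{Slow variables}
Let $X=a-(\delta+P)/M$ and $Y=\log(pv^\gamma)$. Then
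\begin{equation}\label{slow}
X'=2a^2-(1+a)X,\qquad Y'=(3\gamma-1)(a-a_1),\qquad\frac\delta M=\Phi(a):=a-X-\frac{e^Y}{(\beta-a)^{\gamma}}.
\end{equation}
Along an admissible orbit,
\begin{equation}\label{Xb}
-\frac{g+\theta}M\le X\le X_c:=\frac{2\beta^2}{1+\beta}<\beta.
\end{equation}
For fixed $(X,Y)$, the function $\Phi$ is strictly concave and $\pa_a\Phi=1-z$. It is maximal at
$$a_f(Y)=\beta-v_f,\qquad v_f=(\gamma e^Y)^{\frac1{\gamma+1}},$$
and $z\ge1$ if and only if $a\ge a_f$. Define $Y_3<Y_2$ by $a_f(Y_i)=a_i$. The distance to the fold is
$$D=\Phi(a_f)=a_f-gv_f-X\ge\frac\delta M>0,$$
and \eqref{slow} gives
\begin{equation}\label{D}
D'=F(a_f)-(1+a)D-(a-a_f)(\beta+2v_f+2a).
\end{equation}

On admissible orbits, the condition $D\le d_1:=\frac12(\beta-X_c)$ confines $Y$ to a compact set independent of $\theta$. Indeed, $a_f-gv_f\to\beta$ as $Y\to-\infty$, while $D\ge\Phi(a_f)-\Phi(0)\to\infty$ as $Y\to+\infty$. By concavity,
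\begin{equation}\label{near}
D\le d_1\quad\Longrightarrow\quad|a-a_f|\lesssim\sqrt D,\qquad D'=F(a_f)+O(\sqrt D).
\end{equation}
In particular, suppose that $|Y-Y_3|+\sqrt D\le\ell\ll1$ at some time, and let $t$ be the time measured from there. As long as $|t|\ll1$ and the orbit is admissible,
\begin{equation}\label{near3}
|a-a_3|+\sqrt D\lesssim\ell+|t|,\qquad|D'|\lesssim\ell+|t|,\qquad Y'\asymp1,\qquad F(a_f)\asymp Y_3-Y.
\end{equation}
The last relation includes the sign.

\subsection{Crossing the sonic line}
An {\em entry time} is a time at which $z=1$ and $z'\le0$. At such a time $a=a_f$, and $D=\delta/M\le2/M$ by \eqref{q}.

\begin{lemma}[Entry times]\label{entry}
There is $K>0$ such that the following holds for $M$ large, uniformly in $\theta$. If an orbit is admissible up to an entry time $\xi$, then $F(a(\xi))\le KM^{-1/2}$. If it is admissible up to $\xi+M^{-1/2}$, then $|F(a(\xi))|\le KM^{-1/2}$.
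\end{lemma}

\begin{proof}
Here $M=M(\xi)$. Within time $M^{-1/2}$ of $\xi$, and as long as $D\le3/M$, \eqref{near} gives $D'=F(a(\xi))+O(M^{-1/2})$. If $|F(a(\xi))|>KM^{-1/2}$ with $K$ large, then $D$ becomes negative within that time. This happens in the past if $F>0$ and in the future if $F<0$.
\end{proof}

Fix $h=\frac12(a_2-a_1)$ and $\eta\in(0,h^2)$ with $a_f(Y_2+\eta)>a_1$.

\begin{lemma}[Trapping]\label{trap}
There is $M_0$, independent of $\theta$, with the following property. If an orbit is admissible up to a time at which
\begin{equation}\label{trapc}
M\ge M_0,\qquad z\ge1,\qquad Y\ge Y_2+\eta,
\end{equation}
then it never escapes, and \eqref{trapc} holds strictly at all later times. We call such an orbit {\em trapped}. The set of trapped $\theta$ is open and contains all large $\theta$.
\end{lemma}

\begin{proof}
For $Y\ge Y_2+\eta$ we have $F(a_f)\ge c$, so there is no entry time by Lemma \ref{entry}. If $Y=Y_2+\eta$ and $z\ge1$, then $a\ge a_f>a_1$ and $Y'>0$. So \eqref{trapc} persists strictly while the orbit is admissible.

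At an escape time we would have $a'<0$ and
$$\delta'=M\big(F(a)+g(1-a)(\gamma p-v)\big).$$
By Lemma \ref{trans} it suffices to show that this is nonnegative. This is clear if $F(a)\ge0$. If $a_2<a<a_3$, then $Y\ge Y_2$ and convexity give $\gamma p\ge(\beta-a_2)^{\gamma+1}v^{-\gamma}\ge v+(\gamma+1)(a-a_2)$. Hence
$$\delta'\ge M(a-a_2)\big[(1+g)(1-a)-2(a_3-a)\big]>0,$$
since $2a_3<1$. Openness follows from the strict inequalities.

Let $\theta$ be large. While $M\le M_0$ and $q\ge0$, we have $P\ge\theta$ and $q'\le2M_0-(\gamma\theta-M_0)q$. Thus $q=O(1/\theta)$ and $a=\frac g3+O(1/\theta)<a_2$. Then $q$ cannot vanish, since $q'=MF(a)>0$ at a zero. When $M=M_0$, both $z$ and $Y$ are large.
\end{proof}

\begin{lemma}[Viscous shocks]\label{shock}
Let $\theta$ range over a compact subset of $(0,\infty)$. Suppose that an orbit is admissible up to a time at which $M$ is large enough, $a=a_1$, $a'\ge0$ and $z\le1$. Then $a'>0$ or $a''>0$ at this time, and $a$ increases strictly until a time at which $z=1$ and $z'>0$.
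\end{lemma}

\begin{proof}
Let $b=\delta-3a=a'/v$ and $a_*=a_1+h$. By \eqref{q},
$$b'=M\big(F(a)+\sigma(3a-g)\big)+(M\sigma-3v)b.$$
So $b'\ge cM-3b$ while $a_1\le a\le a_*$, $b\ge0$ and $z\le1$. If $z=1$ occurs in this range, then $z'>0$ by Lemma \ref{entry}.

Otherwise $a$ reaches $a_*$ within time $O(M^{-1/2})$, during which $X$ and $Y$ change by $O(M^{-1/2})$. At that moment $\Phi(a_1)\ge-CM^{-1/2}$ and $a_f\ge a_*$, so $\Phi(a_*)\ge c$ by concavity. This bound persists, with a smaller $c$, for a time of order one. During that time, $\delta\ge cM$ whenever $a_*\le a\le a_f$. Thus $a$ keeps increasing and $z'/z\ge cM$. Since $Y+2\log M$ is nondecreasing, $z\gtrsim M^{-2}$. Hence $z$ reaches $1$ transversally within time $O(M^{-1}\log M)$.
\end{proof}

\begin{lemma}[A gap at $Y_3$]\label{gap}
Fix $d>0$ small. Suppose that an orbit is admissible up to a time at which $M$ is large enough, $Y=Y_3$ and $\frac d2\le D\le d$. Then it escapes, and $a>a_1$ from this time until it does.
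\end{lemma}

\begin{proof}
Let $t$ be the time from there. By \eqref{near3}, $F(a_f)\asymp-t$, and $D\ge\frac d4$ for $|t|\le c\sqrt d$. So an entry time has $|t|\ge c\sqrt d$ and $|F(a)|\gtrsim\sqrt d$.

Suppose that $z<1$ at $t=0$. Going backward while $z<1$, \eqref{D} gives $D'\ge c|t|-2D$. Since $D>0$, there is an entry time in $[-C\sqrt d,0)$. There $F(a)\gtrsim\sqrt d$, which contradicts Lemma \ref{entry}.

Hence $z\ge1$ at $t=0$. Going forward while $z\ge1$, \eqref{D} gives $D'\le-ct$. So either the orbit escapes or it has an entry time before $t=C\sqrt d$. In the second case Lemma \ref{entry} forces escape within a further time $M^{-1/2}$. Throughout, $a$ is close to $a_3$.
\end{proof}

\begin{lemma}[Orbits which do not oscillate]\label{class}
Suppose that the orbit $\theta>0$ does not escape, and that $a\ge a_1$ for all large $\xi$ or $a\le a_1$ for all large $\xi$. Then it is trapped or decaying.
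\end{lemma}

\begin{proof}
In the first case $Y$ is nondecreasing, and bounded since $e^Y\le(a-X)v^\gamma$. So $a-a_1$ is integrable, and $a\to a_1$ because $a'>-1$. Then $X\to2a_1^2/(1+a_1)$, and $\delta/M$ has a limit. This limit is zero, since $\delta=3a+a'/v$ has bounded integrals over unit intervals. Hence $p\to a_1(1-a_1)/(1+a_1)$, that is, $\sigma\to-F(a_1)/(3a_1-g)<0$. In the limit $a_f<a_1$, so the orbit is trapped.

In the second case, if $z\ge1$ at a late time, then $a_f\le a_1$ and the orbit is trapped. Otherwise $z<1$ eventually. If $q\ge0$ at a late time, then $q'\ge cM$ from there on, and $a$ exceeds $a_1$. So $q<0$ eventually.
\end{proof}

\section{The shooting argument}\label{shoot}

\begin{proposition}\label{shooting}
If some orbit $\theta>0$ escapes, then some orbit is decaying.
\end{proposition}

\begin{proof}
Assume that no orbit is decaying. Let $J=[\theta_-,\theta_+]\subset(0,\infty)$, where $\theta_-$ escapes and $\theta_+$ is trapped. Increase $M_0$ so that the lemmas of section \ref{large} apply on $J$ for $M\ge M_0$. Below, $o(1)$ denotes a quantity which is small for $M_0$ large.

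A {\em passage} is a time, not later than the escape time, at which $M\ge M_0$, $Y=Y_3$ and $D\le d$. At a passage $Y'>0$, so passages are isolated. A finite limit of passages of converging orbits is a passage, unless the limiting orbit escapes earlier.

\step{1}{A local claim} Let $\theta^\circ\in J$ be a non escaping orbit with finitely many passages. We claim that there are a time $\xi_0$ and an interval $J^\circ$, which is a neighborhood of $\theta^\circ$ in $J$, such that no orbit in $J^\circ$ escapes or has a passage after $\xi_0$.

This is clear if $\theta^\circ$ is trapped. If not, Lemmas \ref{class} and \ref{shock} give arbitrarily late times at which $z>1$. At these times $Y<Y_2+\eta$, so $a>a_1$. We may therefore choose $\xi_0$ and $J^\circ$ so that every orbit in $J^\circ$ is admissible up to $\xi_0$, has no passage in $[\xi_0-1,\xi_0]$, and satisfies
$$M(\xi_0-1)>M_0,\qquad z(\xi_0)>1,\qquad a(\xi_0)>a_1.$$
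For $\theta\in J^\circ$, let $\xi_*(\theta)\in(\xi_0,\infty]$ be the first time after $\xi_0$ of an escape or a passage. Let $O=\{\xi_*<\infty\}$. Then $\theta^\circ\notin O$, and we must show that $O$ is empty.

\step{2}{No tangency at the level $a_1$} Suppose that $a=a_1$ and $a'=0$ at a finite time $\xi\in(\xi_0,\xi_*]$. We show that the orbit is trapped and $\xi_*=\infty$.

If $z(\xi)\ge1$, then $a_f\le a_1$ and \eqref{trapc} holds. Otherwise let $\xi_s\in(\xi_0,\xi)$ be the last time at which $z=1$. It is an entry time, so $a(\xi_s)\ge a_2-o(1)$ by Lemma \ref{entry}. Since $a'>-1$, we get $\xi-\xi_s\ge h$. The second part of Lemma \ref{entry} then shows that $a(\xi_s)$ is within $o(1)$ of $a_2$ or $a_3$. In the latter case \eqref{near3} would give a passage within time $o(1)$ of $\xi_s$, which is excluded. Hence $Y(\xi_s)=Y_2+o(1)$.

By Lemma \ref{shock}, $\xi$ is a strict local minimum of $a$. The same lemma shows that $a$ cannot have crossed $a_1$ upward in $(\xi_s,\xi)$, where $z<1$. So $a\ge a_1$ on $(\xi_s,\xi)$. Using $a'>-1$ again,
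$$Y(\xi)\ge Y(\xi_s)+(3\gamma-1)\frac{h^2}2>Y_2+\eta.$$
By Lemma \ref{shock}, $a$ and $Y$ now increase until $z=1$, and then \eqref{trapc} holds. There is no later passage, since $Y>Y_3$.

\step{3}{Counting cycles} For $\theta\in O$, let $N(\theta)$ be the number of upward crossings of $a_1$ in $(\xi_0,\xi_*)$. These are transversal by step 2. We check that $O$ is open and that $N$ is locally constant.

If $\xi_*$ is an escape time, or a passage with $D<d$, then by transversality nearby orbits have a nearby value of $\xi_*$. There is no upward crossing near $\xi_*$, because $a'<0$ or $a>a_1$ there. If $\xi_*$ is a passage with $D=d$, then by Lemma \ref{gap} the orbit escapes at some $\xi_e\ge\xi_*$, with $a>a_1$ on $[\xi_*,\xi_e]$. Nearby orbits have their value of $\xi_*$ close to this interval, and hence the same $N$.

Suppose that $O$ is not empty. Then a component of $O$ has an endpoint $\theta^\sharp\in J^\circ\setminus O$. On this component $N$ is constant, and $\xi_*\to\infty$ as $\theta\to\theta^\sharp$. The orbit $\theta^\sharp$ does not escape. It is not trapped either, since otherwise $\xi_*=\infty$ nearby. By step 2 its crossings of $a_1$ after $\xi_0$ are transversal, so at most $N$ of them are upward. By Lemma \ref{class} it is decaying. This contradiction proves the claim.

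\step{4}{Conclusion} By step 1, the non escaping orbits with finitely many passages form an open subset of $J$. It contains $\theta_+$ but not $\theta_-$. Let $(\theta^\flat,\theta_+]$ be its last component. The orbit $\theta^\flat$ does not escape, by Lemma \ref{trans}, so it has infinitely many passages.

On non escaping orbits, every passage has $D<\frac d2$ by Lemma \ref{gap}. So passages with $M>M_0$ persist and move continuously with $\theta$. Fix a time $\xi_1$ with $M>M_0$ which is not a passage of $\theta^\flat$. For $\theta>\theta^\flat$ close to $\theta^\flat$, the number of passages after $\xi_1$ is locally constant by step 1, hence constant. But it tends to infinity as $\theta\downarrow\theta^\flat$, a contradiction.
\end{proof}

\section{The cavity orbit}\label{cav}

In this section $\gamma>1$ and $\gamma\ne3$.

\subsection{The inviscid phase portrait}
Let $n=\gamma p$. For $M=\infty$, \eqref{sys} reduces to the self-similar Euler equations
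\begin{equation}\label{euler}
a'=v(q+g-3a),\qquad n'=n(\gamma q-1-a),\qquad q=\frac{F(a)}{n-v}.
\end{equation}
The identity $Y'=(3\gamma-1)(a-a_1)$ still holds. Multiplying \eqref{euler} by $n-v$ gives a polynomial vector field. On the sonic line $n=v>0$, this field points into $\{n>v\}$ where $F>0$ and out of it where $F<0$. It vanishes at the points $S_i=(a_i,\beta-a_i)$, $i=2,3$. In the coordinates $(a,n-v)$, its Jacobian at $S_i$ is
$$v\begin{pmatrix}F_a&-(3a-g)\\(\gamma+1)F_a&-(1-g+4a)\end{pmatrix},\qquad F_a=\frac{dF}{da}(a_i).$$
The eigenvalues are $v\lambda$, where
\begin{equation}\label{eig}
\lambda^2+3\beta\lambda+(3\gamma-1)(a_i-a_1)F_a=0.
\end{equation}
The slopes $m$ of the eigendirections are the zeros of
$$\mathcal S(m)=(3a-g)m+\frac{(\gamma+1)F_a}m-(1-g+4a)-F_a.$$
Along such a direction, $q\to F_a/m$ and $\lambda=(\gamma+1)q-(1-g+4a)$.

The constant term of \eqref{eig} is $\frac12(3g-1)(1-g)$ at $a=g$, and $\frac1{8g}(1-3g)(3-6g-g^2)$ at $a=\frac\beta2$. So $S_2$ is a saddle for $\gamma>3$. For $\gamma\in(1,3)\cup(3,6]$, the point $S_3$ is a node with eigenvalues
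$$\lambda_s=\nu\lambda_w<\lambda_w<0.$$
For $\gamma<3$ the discriminant is $\frac14(17-14g+33g^2)>0$. For $3<\gamma\le6$, the constant term is at most $\frac{71}{96}$, while $\frac94\beta^2\ge\frac{49}{64}$. We call the two eigendirections strong and weak. The weak one has the smaller slope.

The point
$$(a,n)=(\beta,n_0),\qquad n_0=\gamma(\beta-X_c)=\frac{1-g^2}{2g(3+g)},$$
is a saddle of \eqref{euler}, with stable manifold $v=0$. The {\em cavity orbit} is its unstable separatrix in $v>0$, followed as long as $n>v$.

\begin{lemma}[End of the cavity orbit]\label{end}
The cavity orbit reaches the sonic line in finite time. For $\gamma<3$ it ends at $S_3$ along the weak direction. For $\gamma>3$ it ends at a point with $a_2<a\le a_3$, and $a<a_3$ if $\gamma\ge6$.
\end{lemma}

\begin{proof}
Let $\{a_\flat,a_\sharp\}=\{g,\frac\beta2\}$. Consider the segment $n-v=m(a-a_\flat)$, $m=n_0/(\beta-a_\flat)$, which joins the saddle to the sonic point with $a=a_\flat$. On it, $q=2(a-a_\sharp)/m$ and $\gamma q-1-a=-(\frac{2\gamma}m-1)v$. Therefore
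$$\big(n-v-m(a-a_\flat)\big)'=v\,l(a),\qquad l=-\Big(\frac{2\gamma}m-1\Big)n+(m-1)(3a-g-q).$$
The function $l$ is affine, and $l(a_\flat)=\mathcal S(m)$. If $l$ has a constant sign, the cavity orbit starts on the corresponding side of the segment and cannot cross it.

\step{1}{Upper barrier} Take $a_\flat=g$, so that $m=\frac{1+g}{g(3+g)}$. Then
\begin{align*}
l(\beta)&=\frac{1-g}{2g(3+g)}\big[(3+g)(1-2g-g^2)-(5+g)\big]<0,\\
l(g)&=\frac{1-g}{2(1+g)}\Big[\frac{(7+3g)(1-2g-g^2)}{3+g}-(5+g)\Big]<0.
\end{align*}
So the orbit stays in the triangle $0<n-v<m(a-g)$, $v>0$. There $a>g>a_1$, so $Y'\ge c$. Hence the orbit reaches the sonic line in finite time, at a point where $F\le0$.

If $\gamma<3$, this point is $S_3$. The function $\mathcal S$ is convex on $(0,\infty)$ and $\mathcal S(m)<0$, so the strong slope exceeds $m$. The orbit therefore arrives along the weak direction. If $\gamma>3$, then $\mathcal S$ is increasing at $S_2$. Its positive zero exceeds $m$, and the orbit cannot end at $S_2$.

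\step{2}{Lower barrier} Let $\gamma\ge6$ and $a_\flat=\frac\beta2$, so that $m=\frac{2\gamma(1-g)}{3+g}>\frac\gamma2\ge3$. Then
\begin{align*}
2g(3+g)\,l(\beta)&=(2-5g-g^2)(1-g)(3+g)-2(1+g)^2\ge\tfrac{41\cdot95}{36^2}-\tfrac{49}{18}>0,\\
l(\tfrac\beta2)&=-\frac{(1+g)^2}{2(1-g)}+(m-1)\Big(\frac{3-g}4-\frac{1-3g}{2m}\Big)\ge-\tfrac{49}{60}+\tfrac{13}{12}>0.
\end{align*}
So the orbit stays above this segment. At $S_3$, the function $\mathcal S$ is increasing on $[m,\infty)$, because $m^2>\frac23(\gamma+1)\ge(\gamma+1)F_a/(3a-g)$. Hence any real eigendirection has slope in $(0,m)$, and the orbit cannot end at $S_3$.
\end{proof}

\subsection{The exceptional set}
Let $\E_0$ be the set of $\gamma\in(1,3)\cup(3,\infty)$ for which the cavity orbit ends at $S_3$ and is a $C^\infty$ arc up to and including this point. This includes arrival along the strong direction. We define
$$\E=\{3\}\cup\big(\E_0\cap(\gamma_*,\infty)\big).$$

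\begin{proposition}\label{disc}
The set $\E_0$ lies in $(1,6)$ and has no accumulation point in $(1,3)\cup(3,\infty)$.
\end{proposition}

\begin{proof}
\step{1}{Analyticity} If the orbit for $\gamma_0$ does not end at $S_3$, it crosses the sonic line transversally, and a neighborhood of $\gamma_0$ misses $\E_0$. This is the case for $\gamma_0\ge6$.

Otherwise we use the Poincar\'e-Dulac theorem with parameters \cite{Bru,Arn}. For $\gamma$ near $\gamma_0$, there are coordinates near the node, analytic jointly with $\gamma$, in which the field is a constant multiple of
$$\dot x=-x,\qquad\dot y=-\nu(\gamma)y+b(\gamma)x^k.$$
Here $b$ is analytic. We have $k=\nu(\gamma_0)$ if this number is an integer; otherwise $b=0$ and we take $k=1$. The cavity orbit contains a point $(x(\gamma),y(\gamma))$ which is analytic in $\gamma$. An orbit with $x\ne0$ has the form $y=\frac b{\nu-k}x^k+c|x|^\nu$ if $\nu\ne k$, and $y=x^k(c-b\log|x|)$ if $\nu=k$. So, near $\gamma_0$, the set $\E_0$ is the zero set of the analytic function $x\big((\nu-k)y-bx^k\big)$.

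Thus, in each of the intervals $(1,3)$ and $(3,\infty)$, either $\E_0$ has no accumulation point or it is the whole interval. It remains to find one $\gamma\in(1,3)$ outside $\E_0$.

\step{2}{A resonance} Let $\gamma<3$ and $\varepsilon=1-g$. By \eqref{eig}, $\nu=97$ if and only if
\begin{equation}\label{97}
2\cdot98^2\,\varepsilon(2-3\varepsilon)=9\cdot97\,(2-\varepsilon)^2.
\end{equation}
The discriminant is $16\cdot98^2\cdot6112$, which is positive and not a square. So \eqref{97} has an irrational root $\varepsilon\in(0,\frac23)$, and this root defines our $\gamma$. Modulo the prime $97$, \eqref{97} has the simple root $0$. By Hensel's lemma, the field $\mathbb Q(\varepsilon)$ embeds in $\mathbb Q_{97}$ with $\varepsilon\in97\,\mathbb Z_{97}$.

Set $v=\frac\varepsilon2x$, $n=\frac\varepsilon2\frac wx$ and $H=1-\frac\varepsilon2-\varepsilon x$. Up to a change of time, \eqref{euler} becomes $\dot x=A$, $\dot w=\varepsilon B$, where
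$$A=\Big(2-\frac\varepsilon2-\frac{3\varepsilon x}2\Big)(w-x^2)-x(1-x)H,\qquad B=w\Big[\frac{(1-x)H}{1-\varepsilon}-(w-x^2)\Big].$$
The node is at $x=w=1$. Put $t=x-1$. For $\varepsilon=0$ and $w=1$, we have $A=-t(3+t)$ and $B=t(1+t)$. Let $\Lambda$ and $97\Lambda$ be the eigenvalues at the node. Then $\Lambda=(A_x+\varepsilon B_w)/98\equiv-3$ modulo $97$.

Suppose that $\gamma\in\E_0$. By Lemma \ref{end}, the Taylor series $w=1+\sum_{j\ge1}w_jt^j$ of the cavity orbit solves $A\,dw/dt=\varepsilon B$ and is tangent to the weak direction. The coefficient of $t$ gives $w_1(\Lambda-\varepsilon B_w)=\varepsilon B_x$. For $j\ge2$, the coefficient of $t^j$ gives
$$(j-97)\Lambda w_j=\Pi_j(w_1,\dots,w_{j-1}),$$
where $\Pi_j$ is a polynomial with coefficients in $\mathbb Q(\varepsilon)\cap\mathbb Z_{97}$ and constant term in $\varepsilon\mathbb Z_{97}$. By induction, $w_j\in\mathbb Q(\varepsilon)\cap\varepsilon\mathbb Z_{97}$ for $j\le96$. The equation for $j=97$ does not involve $w_{97}$. Hence the polynomial $f=\varepsilon^{-1}\sum_{j\le96}w_jt^j\in\mathbb Z_{97}[t]$ satisfies $A\,df/dt=B$ modulo $t^{98}$, where $w=1+\varepsilon f$. Reducing modulo $97$,
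$$\frac{df}{dt}=-\frac{1+t}{3+t}=-1+\frac2{3+t}\qquad\text{in }\ \mathbb F_{97}[[t]]/(t^{97}).$$
The coefficient of $t^{96}$ is zero on the left and nonzero on the right. So $\gamma\notin\E_0$.
\end{proof}

\section{Escape for small central pressure}\label{esc}

\begin{proposition}\label{small}
Let $\gamma>\gamma_*$, $\gamma\notin\E$. Then all orbits with $\theta>0$ small enough escape.
\end{proposition}

\begin{proof}
Suppose that a sequence of orbits with $\theta\to0$ does not escape. We pass to subsequences freely.

\step{1}{Convergence to the cavity orbit} On the orbit $\theta=0$ we have $P=0$, and $b=\delta-3a$ solves $b'=Ma(1-a)+(M-3)vb$. So $b>0$. Then $\delta'\ge cM$, and $a\to\beta$.

Let $c_0=\frac14(\beta-X_c)$, and let $\kappa<c_0$ be small. By continuity in $\theta$, there is a fixed time at which $M$ is large, $v<\kappa$, and $Y\to-\infty$ as $\theta\to0$. As long as $e^Y\le c_0\kappa^\gamma$, we have $\Phi(\beta-\kappa)\ge2c_0$ by \eqref{Xb}. Thus $a'>0$ when $v=\kappa$, and $v<\kappa$ persists. In this stage $Y'\asymp1$, so $e^Y$ reaches $c_0\kappa^\gamma$ after a time which tends to infinity. At that moment $M\to\infty$, $X=X_c+O(\kappa)+o(1)$, and $v\gtrsim\kappa$ because $\Phi(a)>0$.

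In the equation $a'=v(M\Phi(a)-3a)$, the larger zero of $\Phi$ is attracting, and $a$ lies in a compact part of its basin. We apply the theorem of Tikhonov and Fenichel \cite{Fen}: after the initial time, the solution converges with all its derivatives to the reduced flow, on compact time intervals on which that flow stays in $z>1$. The reduced flow is \eqref{euler}, and it starts within $O(\kappa)$ of $(\beta,n_0)$. We let $\kappa\to0$ along a diagonal sequence and translate time. The orbits then converge in this sense to the cavity orbit, which we take to end at $\xi=0$. Moreover $\bar M=M(0)\to\infty$, and $M\asymp\bar M$ for $|\xi|\le1$.

If the cavity orbit ends where $F<0$, then \eqref{near} makes $D$ negative, which is impossible. By Lemma \ref{end} and since $\gamma\notin\E$, it therefore ends at the node $S_3$ along the weak direction. We will show that it is $C^\infty$ up to $S_3$, which contradicts $\gamma\notin\E$.

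\step{2}{Reaching the node} Differentiating \eqref{q},
\begin{equation}\label{qq}
\frac{q''}M=\Big(\sigma+\frac{1+a}M\Big)q'+Q(a,p,q),\qquad Q=F_a(a)a'+q\sigma'.
\end{equation}
Here $a'=v(q+g-3a)$ and $\sigma'=-a'-\gamma p(\gamma q-1-a)$ are polynomials in $(a,p,q)$. At $S_3$,
$$Q=Q_0(q)=-(\gamma+1)v(q-q_s)(q-q_w),$$
where $q_s<q_w$ are the values of $q$ along the two eigendirections. At $S_3$ and $q=q_w$,
\begin{equation}\label{weak}
\sigma'=v|\lambda_w|>0,\qquad\pa_qQ=-(\nu-1)\sigma'.
\end{equation}
Along the cavity orbit, $q\to q_w$ as $\xi\uparrow0$.

Fix an integer $j>\nu+1$, then $\vartheta>0$ small. For $\tau>0$ small and $|\xi|\lesssim\tau$, let
$$\mathcal H=\frac{q'^2}{2M}-\int_{q_w}^qQ(a,p,\tilde q)\,d\tilde q+C\tau.$$
As long as $|q-q_w|\le\vartheta$, we have $\sigma'\asymp1$ and
$$\mathcal H\ge\frac{q'^2}{2M}+c(q-q_w)^2,\qquad\mathcal H'\le(2M\sigma_++2)\mathcal H+C.$$
By step 1, $\lim_{\tau\to0}\limsup_{\theta\to0}\mathcal H(-\tau)=0$. Gronwall's lemma gives a time $\xi_0\to0$ at which $\sigma=0$ and, for every fixed $K$,
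\begin{equation}\label{H}
\lim_{\tau\to0}\ \limsup_{\theta\to0}\ \sup_{[-\tau,\ \xi_0+K\bar M^{-1/2}]}\mathcal H=0.
\end{equation}
At $\xi_0$ we have $F(a)=q'/M$ and $D=\delta/M$, so $|Y-Y_3|+\sqrt D\lesssim\bar M^{-1/2}$.

Put $t=\xi-\xi_0$ and fix $\ell_0>0$ small. Let $\ell$ be the largest number in $(0,\ell_0]$ such that $|q-q_w|\le\vartheta$ for $|t|\le\ell$. By \eqref{H}, $\bar M\ell^2\to\infty$. For $|t|\le\ell$ we have $\sigma\asymp t$ and $|F(a)|\lesssim\ell$.

\step{3}{Derivative bounds} Let $w=q^{(j)}$ and $S(\ell')=\sup_{|t|\le\ell'}|w|$. We claim that
\begin{equation}\label{reg}
S(\ell/2)\lesssim\ell^{-j}.
\end{equation}
Induction from \eqref{q} and \eqref{qq} gives the rough bound $S(\ell)\lesssim(\bar M\ell)^j$. Differentiating \eqref{qq} $j$ times,
$$\frac{w''}M-\big(\sigma+O(M^{-1})\big)w'-Vw=\mathcal R,\qquad V=j\sigma'+\pa_qQ+O(M^{-1}).$$
By \eqref{weak}, $V\ge c$. The remainder $\mathcal R$ is a polynomial in $q',\dots,q^{(j-1)}$ with bounded coefficients, in which each monomial carries at most $j$ derivatives. For $\frac\ell2\le\ell'\le\ell$ and $0<i<j$, interpolation on $[-\ell',\ell']$ gives
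$$|q^{(i)}|\lesssim\vartheta^{1-i/j}\big(S(\ell')+\ell^{-j}\big)^{i/j}.$$
A monomial with exactly $j$ derivatives has at least two factors. Hence $|\mathcal R|\le C\vartheta S(\ell')+C_\vartheta\ell^{-j}$, with $C$ independent of $\vartheta$.

Since $t\sigma\ge ct^2$, the function $\exp(c'\bar M(t^2-\ell'^2))$ is a supersolution for $c'$ small. By the maximum principle, for $\ell''<\ell'$,
$$S(\ell'')\le\Big(C\vartheta+e^{-c'\bar M(\ell'^2-\ell''^2)}\Big)S(\ell')+C_\vartheta\ell^{-j}.$$
The factor is at most $\frac12$ when $\ell'^2-\ell''^2=C/\bar M$. Iterating gives $S(\ell/2)\lesssim2^{-c\bar M\ell^2}(\bar M\ell)^j+\ell^{-j}$, and \eqref{reg} follows.

\step{4}{No fast departure} Suppose in this step and the next that $\ell\to0$. By \eqref{near3}, $D\lesssim\ell^2$ and $|F(a)|\lesssim\ell$ for $0\le t\lesssim\ell$.

First, $z<1$ for $\frac\ell4\le t\le2\ell$. Indeed, if $z\ge1$ at such a time, then $D'\le F(a_f)\le-c\ell$ while $z\ge1$. So an entry time follows within time $O(\ell)$. At that time $F(a)\le-c\ell$, contradicting Lemma \ref{entry}.

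Next, we claim that $|q'|\lesssim1/\ell$ for $\frac\ell4\le t\le\ell$. Let $\sigma_0\asymp\ell$ be the value of $\sigma$ at a time in this range. Fix $L$ large, so that for $q\ge L$ we have $\sigma'\asymp-q$ and $|F(a)|\le\sigma_0q/8$. Suppose that $|q'|\ge C_*/\ell$ at this time, with $C_*$ large depending on $L$.

By \eqref{qq}, $|q'|$ then grows exponentially, at rate $c\bar M\ell$, as long as $-g\le q\le L$. So $q$ leaves this interval within time $O(\log(\bar M\ell^2)/\bar M\ell)=o(\ell)$, and meanwhile $\sigma$ changes by $o(\ell)$. Since $\delta>0$, it leaves through $L$. After that, \eqref{q} gives $q'\ge M\sigma_0q/8$ while $\sigma\ge\sigma_0/4$. Hence $\sigma$ falls to $\sigma_0/4$ within time $o(\ell)$. This requires $\int q\gtrsim\ell$, so at that moment $q\gtrsim\bar M\ell^2$. From then on $q'\ge-C\bar M\ell$ while $\sigma\ge0$. So $\sigma$ vanishes within a further time $O(1/\bar M\ell)=o(\ell)$. This contradicts $z<1$.

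\step{5}{No slow departure} Rescale by $t=\ell\varsigma$. By steps 3 and 4, $q$ converges uniformly on $-\frac12\le\varsigma\le1$ to a Lipschitz function $\tilde q$, which is $C^{j-1}$ on $[-\frac12,\frac12]$. By \eqref{H}, $\tilde q=q_w$ for $\varsigma\le0$. By the definition of $\ell$, $|\tilde q(1)-q_w|=\vartheta$.

The function $\sigma/\ell$ converges to a $C^1$ function $\tilde\sigma$, positive for $\varsigma>0$, with $\tilde\sigma\sim v|\lambda_w|\varsigma$ near $0$. Since $\bar M\ell^2\to\infty$, the limit of \eqref{qq} in distributions is
$$\tilde\sigma\,\frac{d\tilde q}{d\varsigma}+Q_0(\tilde q)=0.$$
By \eqref{weak}, $f=\tilde q-q_w$ solves $\varsigma\,df/d\varsigma=(\nu-1+o(1))f$ as $\varsigma\downarrow0$. It does not vanish for $\varsigma>0$, since $f(1)\ne0$. So $|f|\ge\varsigma^\nu$ for small $\varsigma$. But $f=O(\varsigma^{j-1})$ and $j-1>\nu$, a contradiction.

Hence $\ell$ is bounded below. By \eqref{reg}, the function $q$ on the cavity orbit is $C^{j-1}$ up to $\xi=0$. Since $j$ is arbitrary and $\sigma'\ne0$ at $\xi=0$, the cavity orbit is a $C^\infty$ arc up to $S_3$.
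\end{proof}

\section{Localization and proof of Theorem \ref{main}}\label{pde}

In this section $(R,a)$ is any profile satisfying \eqref{symb}, $Z\in\RR^3$, and $t$ is again the physical time.

\subsection{Dampening of the profile}
Let $\chi$ be a radial cut off, equal to $1$ for $|x|\le2$ and to $0$ for $|x|\ge3$. Set
$$\log\rho_D=\chi\log\rho_S+(1-\chi)\log\rho_\infty,\qquad u_D=\chi u_S,\qquad\varphi=\log\frac\rho{\rho_D},\qquad w=u-u_D.$$
With $\mathcal A=\mu\Delta+\mu'\nabla\dv$, the system \eqref{NS} reads
\begin{equation}\label{pert}
\left|\begin{array}{l}
\pa_t\varphi+u\cdot\nabla\varphi+\dv w=-w\cdot\nabla\log\rho_D+f_1\\[1mm]
\pa_tw+u\cdot\nabla w+\gamma\rho^{\gamma-1}\nabla\varphi-\rho^{-1}\mathcal Aw\\
\qquad=-w\cdot\nabla u_D-\gamma(\rho^{\gamma-1}-\rho_D^{\gamma-1})\nabla\log\rho_D+(\rho^{-1}-\rho_D^{-1})\mathcal Au_D+f_2.
\end{array}\right.
\end{equation}
The sources $f_i$ are supported in $2\le|x|\le3$, and all their space derivatives are bounded uniformly for $0<s\le1$.

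We use the classical local theory \cite{MN}. Data with $(\rho_0-\rho_\infty,u_0)\in H^\infty$ and $\inf\rho_0>0$ give a unique smooth solution, which depends continuously on the data. It continues as long as an $H^m$ norm, $m\ge3$, stays bounded and the density stays bounded below.

Let $L=(s^{2\beta}+\zeta(x)^2)^{1/2}$, where $\zeta$ is radial, nondecreasing, equal to $|x|$ for $|x|\le3$, smooth away from $0$, and constant for $|x|\ge4$. By \eqref{symb},
\begin{equation}\label{bg}
\rho_D^{-1}\asymp L^{2-r},\quad\rho_D^{\gamma-1}\asymp L^{2-2r},\quad|\nabla^ju_D|\lesssim L^{1-r-j},\quad|\nabla^{j+1}\log\rho_D|\lesssim L^{-j-1},\quad|\pa_tL|\lesssim L^{1-r}.
\end{equation}
Let $\psi=sL^{-r}\le1$ and $\omega=e^{A\psi}$, with $A$ a large constant. This bounded weight plays the role of Alinhac's ghost weight \cite{Ali}. For $\kappa\ge1$, define
$$e_j^\varphi=\omega L^{2j-3-2\kappa}|\nabla^j\varphi|^2,\qquad e_j^w=\omega L^{2j-5-2\kappa+2r}|\nabla^jw|^2,\qquad e_j=e_j^\varphi+e_j^w,\qquad E_{k,\kappa}=\int e_0+e_k.$$
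The renormalized unknown is $W(\tau,Z)=(\varphi,s^{1-\beta}w)(t,x)$, where $\tau=-\log s$. We write $\tau_0=-\log T$.

\begin{proposition}[Stability modulo finitely many directions]\label{stab}
There are integers $k$, $N$, functions $\Psi_1,\dots,\Psi_N\in C_c^\infty(\RR^3;\RR^4)$ and $\varepsilon>0$ such that the following holds for $T$ small. Let $W_*\in C_c^\infty$ be any data with $E_{k+2,1}\le T^{2\beta}$. Then there is $(c_i)\in\RR^N$ such that the solution of \eqref{pert} with $W(\tau_0)=W_*+\sum c_i\Psi_i$ is smooth on $[0,T)$ and satisfies $E_{k+2,1}\le\varepsilon^2$. The same statement holds within the spherically symmetric class.
\end{proposition}

\subsection{The energy estimate}
By the {\em linear system} we mean \eqref{pert} without $f_1,f_2$, linearized at $(\varphi,w)=0$. We consider it also with the undamped background $(\rho_S,u_S)$, in which case $\zeta=|x|$.

\begin{lemma}\label{energy}
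Given $\kappa$, for $k$ large there are $A$, $K$ and $C$ such that, for $T$ small, smooth solutions of the linear system with all weighted norms finite satisfy
\begin{equation}\label{en}
\frac d{dt}E_{k,\kappa}\le Cs^{-1-2\beta\kappa}\|W\|^2_{L^2(|Z|\le K)}.
\end{equation}
For $\kappa=1$, solutions of \eqref{pert} with $E_{k,1}\le\varepsilon^2$ and $\varepsilon$ small satisfy \eqref{en} with the additional term $C\varepsilon$.
\end{lemma}

\begin{proof}
We pair the equations, and their derivatives of order $k$, with the weighted unknowns. By \eqref{bg}, every term carries the factor $L^{-r}$. Below, $c$ and $C$ are independent of $k$ and $A$, and $C_k$ is independent of $A$.

\step{1}{Transport} Let $D_t=\pa_t+u_D\cdot\nabla$. For $|x|\le2$, and everywhere in the undamped case,
$$sD_t\log L=-\frac{\beta+a|Z|^2}{\la Z\ra^2},\qquad D_t\psi=-L^{-r}\,\frac{rv|Z|^2}{\la Z\ra^2}.$$
In the remaining region, $D_t\psi=-L^{-r}(1+O(s))$. So $D_t\log\omega\le-cAL^{-r}|Z|^2\la Z\ra^{-2}$ everywhere.

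Near $Z=0$ we have $s\nabla u_D=-a(0)I+O(|Z|^2)$. The weight $L^{2k}$ and the leading part of $[\nabla^k,u_D\cdot\nabla]\varphi$ together contribute
$$-\frac{2k}s\big(v(0)+O(|Z|^2)\big)e_k^\varphi.$$
This is at most $-ckL^{-r}e_k^\varphi$ for $|Z|\le Z_0$, with $Z_0$ independent of $k$. Elsewhere it is at most $C_kL^{-r}e_k^\varphi$.

\step{2}{Viscosity and pressure} For any vector field, $-\int f\cdot\mathcal Af\ge\min(\mu,1)\int|\nabla f|^2$. We apply this to $\nabla^kw$ multiplied by the square root of its weight and of $\rho_D^{-1}$. This yields the dissipation $-c\int L^{-r}e_{k+1}^w$, with an error $C_k\int L^{-r}(1+A\psi)^2e_k^w$.

In the pressure term we move one derivative from $\nabla^{k+1}\varphi$ by integration by parts. The top order couplings are then bounded by $C\int L^{-r}(e_k^\varphi e_{k+1}^w)^{1/2}$. Each remaining term contains a factor with fewer than $k$ derivatives of $\varphi$ or at most $k$ derivatives of $w$. By Cauchy-Schwarz,
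\begin{align*}
\frac{dE_{k,\kappa}}{dt}+c\int L^{-r}e_{k+1}^w\le{}&\int L^{-r}\big[(C-ck)1_{|Z|\le Z_0}+C_k1_{|Z|>Z_0}\big]e_k^\varphi-cA\int L^{-r}\frac{|Z|^2}{\la Z\ra^2}(e_0+e_k)\\
&+C_k\int L^{-r}(1+A\psi)^2\Big(\sum_{j<k}e_j^\varphi+\sum_{j\le k}e_j^w\Big).
\end{align*}

\step{3}{Interpolation} Fix $k$ large, and then $A$ large. The coefficient of $L^{-r}e_k^\varphi$ is then at most $-1$ everywhere. Cover $\RR^3$, with bounded overlap, by balls of radius comparable to $L$ on which $L$ is comparable to a constant.

On the balls where $A\psi\le1$ we have $1\le\omega\le e$. There, interpolation bounds the last integral by $C_k\int L^{-r}(e_0+e_k)$, which the term with $A$ absorbs. The other balls lie in a region $|Z|\le K$. There, interpolation bounds the last integral by a small multiple of $\int L^{-r}(e_k^\varphi+e_{k+1}^w)$, plus a multiple of $s^{-1}\int_{|Z|\le K}e_0$. This proves \eqref{en}, with a small multiple of $\int L^{-r}(e_{k+1}^w+\sum_{j\le k}e_j)$ to spare on the left.

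\step{4}{Nonlinear terms} If $E_{k,1}\le\varepsilon^2$, Sobolev's inequality on the same balls gives
\begin{equation}\label{point}
L^j|\nabla^j\varphi|+L^{j+r-1}|\nabla^jw|\lesssim\varepsilon L\lesssim\varepsilon,\qquad j\le k-2.
\end{equation}
We repeat the computation with the full $u$ and $\rho$ on the left hand side of \eqref{pert}. The commutators contain at most $k$ derivatives on $\varphi$, at most $k+1$ on $w$, and at most $k+2$ in total. So in each product all factors but one obey \eqref{point}. The new terms are therefore $O(\varepsilon)$ times the spare quantity of step 3, and they are absorbed. The sources contribute $O(\sqrt{E_{k,1}})$.
\end{proof}

\subsection{Linear theory}
In the variables $(\tau,Z)$, the undamped linear system is autonomous, say $\pa_\tau W=\mathcal LW$. Moreover $E_{k,\kappa}=s^{-2\beta\kappa}\|W\|_{k,\kappa}^2$, for a Hilbert norm which does not depend on time. Fix $k$ so large that Lemma \ref{energy} applies to $(k,2)$ and to $(k+2,1)$. Let $\mathbb H$ be the completion of $C_c^\infty$ for $\|\cdot\|_{k,2}$.

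For data in $C_c^\infty$, a solution exists with all weighted norms finite. To see this, solve the damped linear system, whose coefficients are bounded, and let $T\to0$ for fixed $\tau-\tau_0$. The bounds \eqref{en} are uniform, and the backgrounds agree for $|Z|\le2e^{\beta\tau}$. The solution is unique by \eqref{en}. By density we obtain a strongly continuous semigroup $S(\tau)$ on $\mathbb H$, and \eqref{en} gives
$$\|S(1)W\|_{\mathbb H}^2\le e^{-4\beta}\|W\|^2_{\mathbb H}+C\int_0^1\|S(\tau)W\|^2_{L^2(|Z|\le K)}d\tau.$$
The map $W\mapsto S(\cdot)W$ is compact into $L^2((0,1)\times\{|Z|\le K\})$, since the equation controls $\pa_\tau W$ locally. Hence the essential spectral radius of $S(1)$ is at most $e^{-2\beta}$.

Outside the disc of that radius, the spectrum consists of isolated eigenvalues of finite multiplicity \cite[Chapters IV--V]{EN}. Choose $\lambda\in(\beta,2\beta)$ so that $S(1)$ has no spectrum on the circle of radius $e^{-\lambda}$. We obtain a finite rank projection $\Pi$ commuting with $S$, a Euclidean norm $|\cdot|$ on its range, and $\lambda_-<\lambda<\lambda_+$, such that
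\begin{equation}\label{split}
\|S(\tau)(1-\Pi)\|\lesssim e^{-\lambda_+\tau},\qquad\la\mathcal Lh,h\ra\ge-\lambda_-|h|^2\quad\text{for }h\in\Pi\mathbb H.
\end{equation}
By density, we can choose $\Psi_1,\dots,\Psi_N\in C_c^\infty$ whose projections form a basis of $\Pi\mathbb H$.

\subsection{Closing the bootstrap}
\begin{proof}[Proof of Proposition \ref{stab}]
Let $\chi_1(x)$ be a radial cut off, equal to $1$ for $|x|\le1$ and supported in $|x|\le2$. Let $\widetilde W=\chi_1W$ and $E=E_{k+2,1}$. Then $\pa_\tau\widetilde W=\mathcal L\widetilde W+G$, where $G$ consists of the nonlinear terms of \eqref{pert} and of commutators with $\chi_1$. These terms contain at most two derivatives.

Assume that $E\le\varepsilon^2$. The nonlinear terms gain a factor $\varepsilon L$ by \eqref{point}, which compensates the change from $\kappa=1$ to $\kappa=2$. The commutators are supported where $L\asymp1$. Since also $sL^{-r}\le1$, we obtain
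\begin{equation}\label{Gb}
\|G(\tau)\|_{\mathbb H}\lesssim e^{-2\beta\tau}.
\end{equation}

The data $W_*$ satisfy $\|\chi_1W_*\|_{\mathbb H}\lesssim T^{2\beta}$. For each $h\in\Pi\mathbb H$ with $|h|\le e^{-\lambda\tau_0}$, choose $(c_i)$ so that $\Pi\widetilde W(\tau_0)=h$. Then $|c_i|\lesssim T^\lambda$ and $E(0)\lesssim T^{2(\lambda-\beta)}$. Consider the maximal interval on which the solution exists and
$$E\le\varepsilon^2,\qquad|\Pi\widetilde W|\le e^{-\lambda\tau}.$$
On it, Duhamel's formula with \eqref{split} and \eqref{Gb} gives $\|\widetilde W\|_{\mathbb H}\lesssim e^{-\lambda\tau}$. By Lemma \ref{energy},
$$\frac{dE}{dt}\lesssim s^{-1+2(\lambda-\beta)}+1,\qquad\text{so}\qquad E\lesssim T^{2(\lambda-\beta)}+T\ll\varepsilon^2.$$
Before time $T$, this bound allows the solution to be continued. So the interval can end before $T$ only through $|\Pi\widetilde W|=e^{-\lambda\tau}$. At such a time,
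$$\frac d{d\tau}\big(e^{2\lambda\tau}|\Pi\widetilde W|^2\big)\ge2(\lambda-\lambda_-)-Ce^{(\lambda-2\beta)\tau}>0.$$
If every $h$ had a finite exit time, the normalized exit point would therefore define a continuous retraction of a ball onto its boundary. By Brouwer's theorem, some $h$ gives a solution on all of $[0,T)$. The whole argument can be run in the spherically symmetric class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{disc}, the set $\E$ has the stated properties. Let $\gamma>\gamma_*$, $\gamma\notin\E$. Proposition \ref{small} gives an escaping orbit, Proposition \ref{shooting} gives a decaying one, and Lemma \ref{prof} gives the profile.

We apply Proposition \ref{stab}, with $W_*=0$ in the symmetric class for the second part and with general $W_*$ for the third. The data have positive density and equal $(\rho_\infty,0)$ outside a compact set. By \eqref{point}, $|\varphi|\lesssim L$ and $|w|\lesssim L^{2-r}\lesssim1$. Since $L=s^\beta\la Z\ra$ near the origin, and $R$ and $a|Z|$ tend to zero at infinity, the rescaled solution converges uniformly to the profile. The rates follow, with $c_\rho=\max R$ and $c_u=\max a|Z|$.
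\end{proof}

\begin{thebibliography}{99}
\bibitem{Ali} S. Alinhac, {\em The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001), 597--618.
\bibitem{Arn} V. I. Arnold, {\em Geometrical methods in the theory of ordinary differential equations}, 2nd ed., Springer, 1988.
\bibitem{Bru} N. N. Brushlinskaya, {\em A finiteness theorem for families of vector fields in the neighborhood of a singular point of Poincar\'e type}, Funct. Anal. Appl. 5 (1971).
\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, {\em Smooth imploding solutions for 3D compressible fluids}, arXiv:2208.09445.
\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani, {\em Non-radial implosion for compressible Euler and Navier-Stokes in $\mathbb T^3$ and $\RR^3$}, arXiv:2310.05325.
\bibitem{CKW} P. Carter, E. Knobloch, M. Wechselberger, {\em Transonic canards and stellar wind}, Nonlinearity 30 (2017).
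\bibitem{CLZ} G.-Q. G. Chen, L. Liu, S. Zhu, {\em Development of implosions of solutions to the three-dimensional degenerate compressible Navier-Stokes equations}, arXiv:2603.10141.
\bibitem{EN} K.-J. Engel, R. Nagel, {\em One-parameter semigroups for linear evolution equations}, Springer, 2000.
\bibitem{Fen} N. Fenichel, {\em Geometric singular perturbation theory for ordinary differential equations}, J. Differential Equations 31 (1979), 53--98.
\bibitem{GIL} P. Germain, T. Iwabuchi, T. L\'eger, {\em Backward self-similar solutions for compressible Navier-Stokes equations}, arXiv:1911.00339.
\bibitem{GH} Y. Gu, X. Huang, {\em Implosion for the three-dimensional full compressible Navier-Stokes equations}, arXiv:2612.07259.
\bibitem{Hun} C. Hunter, {\em On the collapse of an empty cavity in water}, J. Fluid Mech. 8 (1960), 241--263.
\bibitem{Laz} R. B. Lazarus, {\em Self-similar solutions for converging shocks and collapsing cavities}, SIAM J. Numer. Anal. 18 (1981), 316--371.
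\bibitem{LX} Z. Lei, Z. Xin, {\em On scaling invariance and type-I singularities for the compressible Navier-Stokes equations}, arXiv:1710.02253.
\bibitem{Mat} B. J. Matkowsky, {\em On boundary layer problems exhibiting resonance}, SIAM Rev. 17 (1975), 82--100.
\bibitem{MN} A. Matsumura, T. Nishida, {\em The initial value problem for the equations of motion of viscous and heat-conductive gases}, J. Math. Kyoto Univ. 20 (1980), 67--104.
\bibitem{MRRS1} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, {\em On the implosion of a compressible fluid I: smooth self-similar inviscid profiles}, Ann. of Math. 196 (2022), 567--778.
\bibitem{MRRS2} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, {\em On the implosion of a three dimensional compressible fluid}, arXiv:1912.11009; published as {\em On the implosion of a compressible fluid II: singularity formation}, Ann. of Math. 196 (2022), 779--889.
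\bibitem{SWWZ} F. Shao, S. Wang, D. Wei, Z. Zhang, {\em Blow-up of the 3-D compressible Navier-Stokes equations for monatomic gases}, arXiv:2501.15701.
\bibitem{SW} P. Szmolyan, M. Wechselberger, {\em Canards in $\RR^3$}, J. Differential Equations 177 (2001), 419--453.
\bibitem{Xin} Z. Xin, {\em Blowup of smooth solutions to the compressible Navier-Stokes equation with compact density}, Comm. Pure Appl. Math. 51 (1998), 229--240.
\end{thebibliography}

\end{document}
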